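\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath,latexsym}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{prop}{\sc Proposition}[section]
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{rk}{\sc Remark}[section]
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\Sp{\mathbb{S}}
\def\HH{{\cal H}}
\def\EE{{\cal E}}
\def\ve{\varepsilon}
\def\var{\mathrm{var}}
\def\dist{\mathrm{dist}}
\def\diam{\mathrm{diam}}
\def\qed{\hfill$\Box$}

\begin{document}

\title{Long nodal lines and the variance of the nodal count\\ of random spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Bogomolny--Schmit conjecture predicts that the number of nodal domains of a Gaussian spherical harmonic of degree $n$ has variance $n^{2+o(1)}$. The upper bounds in the literature have exponent $4-2/15$ on the sphere and $7/2$ for the random plane wave. We prove the bound $n^{9/4+\ve}$.

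The main ingredient is a power-saving estimate on the number of long nodal lines. A disc of radius $L$, in units of the wavelength, meets $O(L^{3/4+\ve})$ nodal lines of diameter at least $L$, in mean square. The proof uses neither positive association nor finite energy. We also show that the conjectured upper bound would follow if $3/4$ could be replaced by $1/2$.
\end{abstract}

\section{Introduction and main result}
\label{sec:intro}

The fluctuations of Gaussian excursion sets are best understood for the Lipschitz--Killing curvatures (LKCs). These functionals are additive and can be written as integrals of the field and its derivatives, so their variance and limit law can be read from a Wiener chaos expansion. This was done by Estrade and Le\'on \cite{EL} and by Kratz and Vadlamani \cite{KV} in Euclidean space, and in \cite{CM} for the Euler--Poincar\'e characteristic of random spherical harmonics; see also \cite{Wi} for the nodal length. The number of connected components has no such representation. Other methods give limit theorems for it when the field is weakly dependent \cite{BMM1,BMM2,McA}, but they do not cover the example that started the subject, the nodal domains of a random Laplace eigenfunction.

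Let $\Sp$ be the sphere of radius $n$ in $\real^3$, with its geodesic distance, and let $f$ be the Gaussian spherical harmonic of degree $n$ on $\Sp$. Thus $f$ is centred and
$$
\E[f(x)f(y)]=P_n\big(\cos(\dist(x,y)/n)\big),
$$
where $P_n$ is the Legendre polynomial. With this scaling the wavelength is of order one. Almost surely $\{f=0\}$ is a finite union of disjoint smooth loops, the {\it nodal lines}. We write $N_n$ for their number, so that $f$ has $N_n+1$ nodal domains. If $b_0,b_1$ are the Betti numbers of the excursion set $\{f\ge0\}$, then $N_n=b_0+b_1$, whereas the LKC of order zero is $b_0-b_1$.

Nazarov and Sodin \cite{NS1} proved that $N_n/n^2$ concentrates around a positive constant. The percolation model of Bogomolny and Schmit \cite{BS} predicts, in the form stated in \cite{NS2}, that
\begin{equation}\label{eq:BS}
n^{2-\ve}<\var(N_n)<n^{2+\ve}\qquad\text{for every $\ve>0$ and all large $n$.}
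\end{equation}
A lower bound $n^{\sigma}$, with a small $\sigma>0$, is proved in \cite{NS2}, and the concentration inequality of \cite{NS1} gives the upper bound $n^{4-2/15}$. For the random plane wave in a region of size $R$, which is the flat analogue with $R$ in the role of $n$, Priya \cite{Pr} obtained $R^{4-1/8}$, and Beliaev, McAuley and Muirhead \cite{BMM2} obtained $R^{7/2}$. Our main result is the following.

\begin{theo}\label{th:var}
For every $\ve>0$ there is $C_\ve<\infty$ such that, for all $n\ge1$,
$$
\var(N_n)\le C_\ve\, n^{9/4+\ve}.
$$
\end{theo}

The obstacle to a chaos expansion of $N_n$ comes from the long nodal lines. For $x\in\Sp$, let $M_L(x)$ be the number of nodal lines of diameter at least $L$ that meet the disc $B(x,2L)$. Its law does not depend on $x$. Counting the zeros of $f$ along curves shows that $M_L$ is at most of order $L$. We know of no earlier bound with a smaller exponent.

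\begin{theo}\label{th:long}
For every $\ve>0$ there is $C_\ve<\infty$ such that, for all $n\ge1$ and $L\ge10$,
$$
\E\big[M_L^2\big]\le C_\ve\,L^{3/2+\ve}.
$$
In particular, the mean number of nodal lines of diameter at least $L$ is $O(n^2L^{-5/4+\ve})$.
\end{theo}

Theorem \ref{th:var} is the case $a=3/4$ of a general transfer principle.

\begin{theo}\label{th:transfer}
Let $a\in[1/2,1]$. Suppose that, for every $\ve>0$, $\E[M_L^2]=O(L^{2a+\ve})$ uniformly in $n$ and $L\ge10$. Then $\var(N_n)=O(n^{3/2+a+\ve})$ for every $\ve>0$.
\end{theo}

\begin{rk}
We do not prove the upper bound in \eqref{eq:BS}. Theorem \ref{th:transfer} reduces it to the case $a=1/2$, while the percolation model predicts that $M_L$ is of order one.
\end{rk}

The idea behind Theorem \ref{th:long} is as follows. Suppose that a square of side $s$ is often crossed horizontally by $m$ positive domains. By symmetry, it is equally often crossed vertically by $m$ negative domains. To pass from one picture to the other, the topology must change in about $m^2$ places. On the other hand, a Poincar\'e-type inequality shows that two events of substantial probability are only about $s^{3/2}$ such changes apart. Hence $m$ is at most of order $s^{3/4}$.

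Several ingredients have precedents. The statement that large sets are close in a Hamming-type distance is the blowing-up principle, see Marton \cite{Ma}. We express it through a first-passage functional, whose variance we bound by a martingale argument as in Kesten \cite{Ke}. The control of that martingale by the density of critical values is the mechanism of the covariance formula in \cite{BMM2}. Gaussian concentration was used as a substitute for positive association, for the random plane wave, by Muirhead, Rivera and Vanneuville \cite{MRV}. The multiscale argument on curves in Section \ref{subsec:oblong} is in the spirit of Aizenman and Burchard \cite{AB}.

For Theorem \ref{th:transfer} we return to the chaos method. In \cite{KV}, the Crofton formula writes an LKC as an invariant average of simpler functionals. Here we write the number of nodal lines of a given size as an average, over the sphere, of counts that depend on few modes of $f$. The second chaos vanishes by homogeneity, which is a form of Berry's cancellation (see \cite{GMPPS}). A chaos expansion of a cluster count was used earlier, for the discrete Gaussian free field, in \cite{MM}.

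Section \ref{sec:prelim} fixes the notation and collects the estimates on spherical harmonics that we need. Theorem \ref{th:long} is proved in Sections \ref{subsec:passage} to \ref{subsec:oblong}, and Theorem \ref{th:transfer} in Sections \ref{subsec:local} and \ref{subsec:chaosbound}. Section \ref{sec:discussion} discusses the remaining gap.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Setup and notation}

Let $\nu$ be the uniform probability measure on $\Sp$. Let $\HH$ be the space of real spherical harmonics of degree $n$, with the inner product $\langle g,h\rangle=(2n+1)\int gh\,d\nu$. Then $f$ is a standard Gaussian vector of $\HH$, and every $h\in\HH$ satisfies $\Delta h=-(1+1/n)h$. The function $\psi_x=P_n(\cos(\dist(x,\cdot)/n))$ is a unit vector of $\HH$, and $\langle h,\psi_x\rangle=h(x)$.

Constants $C,c$ do not depend on $n$ or on the scales $L,s$. By Courant's theorem, $N_n\le(n+1)^2$, so we may and do assume that $n$ is large.

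A {\it chart} is the exponential map at a point of $\Sp$, with a choice of orthonormal frame, restricted to the disc of radius $n/2$ in $\real^2$. It is $1$-Lipschitz and uniformly bi-Lipschitz, and we use it to identify points of $\real^2$ with points of $\Sp$. A {\it cell} is a closed unit square of the grid $\mathbb Z^2$ in a chart. For a cell $c$ with centre $x$ we put $\psi_c=\psi_x$. Since $1-n(n+1)\theta^2/4\le P_n(\cos\theta)\le1$,
\begin{equation}\label{eq:psi}
\tfrac12\le\psi_c\le1\qquad\text{on }c.
\end{equation}

\subsection{It\^o--Wiener chaos expansions}

Every square integrable functional of $f$ has an orthogonal expansion $X=\E X+\sum_{q\ge1}I_q(g^{(q)})$, with symmetric kernels $g^{(q)}\in\HH^{\otimes q}$, and
$$
\E[I_q(g)I_q(g')]=q!\,\langle g,g'\rangle .
$$
If $X$ depends only on the orthogonal projection of $f$ onto a subspace $V$, then $g^{(q)}\in V^{\otimes q}$. We write $\Pi_{\ge4}X=\sum_{q\ge4}I_q(g^{(q)})$. See \cite{NP} for these facts.

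We also use the martingale form of the variance. Let $(B_t)_{0\le t\le1}$ be a standard Brownian motion in $\HH$ with $B_1=f$. For a bounded measurable $\Phi:\HH\to\real$, put $u(t,g)=\E\,\Phi(g+\sqrt{1-t}\,f)$. This function is smooth for $t<1$, and It\^o's formula gives
\begin{equation}\label{eq:ito}
\var\,\Phi(f)=\int_0^1\E\|\nabla u(t,B_t)\|^2\,dt .
\end{equation}

\subsection{Local estimates}

\begin{lem}\label{lem:local}~
\begin{itemize}
\item[(i)] For every $h\in\HH$ and every integer $1\le s\le n/10$, $\displaystyle\sum_{c\subset[-s,s]^2}\sup_c h^2\le Cs\|h\|^2$, the sum being over the cells of a chart.
\item[(ii)] Let $e$ be a side of a cell $c$. Let $k$ be the number of zeros of $f$ on $e$, or the number of critical points of the restriction of $f/\psi_c$ to $e$. Then $\Pb(k>t)\le C2^{-t/2}$ for $t\ge0$.
\item[(iii)] With probability at least $1-Cn^{-25}$, we have $\|f\|\le n$ and $\max(|f|,|\nabla f|)\ge n^{-30}$ everywhere on $\Sp$.
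\end{itemize}
\end{lem}

{\bf Proof:} (i) On a compact manifold, an $L^2$-normalised eigenfunction of frequency $\lambda$ has squared $L^2$ norm at most $Cr$ on any ball of radius $r\ge1/\lambda$; see Sogge \cite{So}. In our units, the integral of $h^2$ with respect to area over a disc of radius $R\ge1$ is therefore at most $CR\|h\|^2$. By the interior elliptic estimate, $\sup_ch^2$ is at most a constant times the integral of $h^2$ over the concentric disc of radius $2$. These discs have bounded overlap, and (i) follows.

(ii) In a chart, $f$ extends to an entire function of two variables. A complex point within distance $4$ of $c$ corresponds to a point $p$ of the complexified unit sphere with $|\mathrm{Im}\,p|\le C/n$. At such a point the addition theorem gives
$$
\E|f|^2=P_n(p\cdot\bar p)=P_n(1+2|\mathrm{Im}\,p|^2)\le C .
$$
Since $\|\psi_c\|=1$, also $|\psi_c|\le C$ there. Parametrise the line containing $e$ by $z$, with $z=0$ at the midpoint of $e$. Let $W$ be either $f$ or $f'\psi_c-f\psi_c'$. By Cauchy's formula, $S=\sup_{|z|\le2}|W|$ has a bounded second moment. The variable $W(0)$ is Gaussian with variance bounded below, by \eqref{eq:psi} and because $f(0)$ and $f'(0)$ are independent. Jensen's formula gives $2^k\le S/|W(0)|$, so
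$$
\Pb(k>t)\le\Pb(S>2^{t/2})+\Pb(|W(0)|<2^{-t/2})\le C2^{-t/2}.
$$

(iii) The variable $\|f\|^2$ is $\chi^2$ with $2n+1$ degrees of freedom, so $\Pb(\|f\|>n)\le Ce^{-n}$. If $\|f\|\le n$, the $C^2$ norm of $f$ is at most $Cn$. Let $\beta=n^{-30}$. If moreover $|f|,|\nabla f|<\beta$ somewhere, then $|f|,|\nabla f|\le Cn\beta$ at one of the $Cn^2\beta^{-2}$ points of a $\beta$-net. The vector $(f,\nabla f)(x)$ has a bounded density on $\real^3$, so this has probability at most $Cn^2\beta^{-2}(n\beta)^3=Cn^{-25}$. \qed

\subsection{Harmonics about two poles}

For $x\in\Sp$, let $(e^x_m)_{|m|\le n}$ be the orthonormal basis of the complexification of $\HH$ in which the rotation of angle $\phi$ about $x$ acts by $e^{im\phi}$. If $\dist(x,y)=n\theta$, then
$$
|\langle e^x_m,e^y_{m'}\rangle|=|d^n_{mm'}(\theta)|,\qquad |e_m^x(y)|=|d^n_{m0}(\theta)|,
$$
where $d^n_{mm'}$ is Wigner's function. We use the following classical facts, see \cite[Chapter 4]{VMK}. The function $v=\sqrt{\sin\theta}\,d^n_{mm'}(\theta)$ satisfies $\int_0^\pi v^2\,d\theta=2/(2n+1)$ and
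\begin{equation}\label{eq:ode}
v''+\omega v=0,\qquad \omega(\theta)=\Big(n+\frac12\Big)^2-\frac{m^2+m'^2-2mm'\cos\theta-1/4}{\sin^2\theta}.
\end{equation}
Also, for $m\ge0$,
$$
|d^n_{\pm m,0}(\theta)|=\sqrt{\tfrac{(n-m)!}{(n+m)!}}\,\sin^m\theta\,|P_n^{(m)}(\cos\theta)| .
$$
Since $|P_n^{(m)}|\le P_n^{(m)}(1)=(n+m)!/(2^mm!\,(n-m)!)$ on $[-1,1]$, it follows that
\begin{equation}\label{eq:highmodes}
|e^x_m(y)|\le \dist(x,y)^{|m|}/|m|!\,.
\end{equation}

For an integer $1\le J\le n$, let $V_x\subset\HH$ be the real subspace whose complexification is spanned by the $e_m^x$ with $|m|\le J$. Let $\pi_x$ be the orthogonal projection onto $V_x$.

\begin{lem}\label{lem:poles}
Let $\dist(x,y)=n\theta$ and $r=n\sin\theta$. Then
$$
\max_{|m|\le J}\|\pi_ye_m^x\|^2\le \frac{CJ}{r},\qquad \|\pi_y\pi_x\|^2\le C\min\Big(1,\frac{J^2}{r}\Big).
$$
\end{lem}

{\bf Proof:} The second bound follows from the first, because the operator norm is at most the Hilbert--Schmidt norm. The first is trivial if $r<10J$ or $J>n/20$. In the remaining case it suffices to show that $v^2\le C/n$, for $|m|,|m'|\le J$, on the interval $I=\{\theta:n\sin\theta\ge10J\}$. This interval contains $[\pi/6,5\pi/6]$.

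On $I$ we have $n^2/2\le\omega\le2n^2$ and $|\omega'|\le CJ^2/\sin^3\theta$, so $\int_I|\omega'|/\omega\le C$. The energy $U=v'^2+\omega v^2$ satisfies $|U'|=|\omega'|v^2\le U|\omega'|/\omega$. Hence $\sup_IU\le C\inf_IU$.

Now multiply \eqref{eq:ode} by $\chi^2v$, where $\chi$ is a fixed cutoff supported in $[\pi/6,5\pi/6]$ and equal to $1$ on $[\pi/3,2\pi/3]$, and integrate by parts. This gives $\int\chi^2U\le Cn^2\int v^2\le Cn$. So $U\le Cn$ on $I$, and therefore $v^2\le C/n$ on $I$. \qed

\section{Proof of the theorems}
\label{sec:proof}

There are three steps:
\begin{enumerate}
\item to bound the number of positive domains that cross a square (Sections \ref{subsec:passage} and \ref{subsec:square});
\item to show that every long nodal line crosses one of a few prescribed squares, which gives Theorem \ref{th:long} (Section \ref{subsec:oblong});
\item to bound the variance of the number of nodal lines of a given size through its chaos expansion, which gives Theorem \ref{th:transfer} (Sections \ref{subsec:local} and \ref{subsec:chaosbound}).
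\end{enumerate}

\subsection{A first-passage functional and its variance}
\label{subsec:passage}

Fix a chart, an integer $2\le s\le n/10$ and the square $Q=[-s,s]^2$. Fix also integers $m,\kappa\ge1$.

A {\it route} consists of cells $c_1,\dots,c_r$ of $Q$, sides $e_0,\dots,e_r$ and points $x_j\in e_j$, such that
\begin{itemize}
\item $e_{j-1}$ and $e_j$ are sides of $c_j$, for $1\le j\le r$;
\item $e_0$ lies on the left side of $Q$, and $e_r$ on the right side.
\end{itemize}
Its $j$-th {\it step} goes from $x_{j-1}$ to $x_j$ in $c_j$. This step is {\it free} for a function $g$ if $x_{j-1}$ and $x_j$ belong to the same component of $c_j\cap\{g>0\}$. A family of $m$ routes is {\it admissible} if each cell carries at most $\kappa$ steps in total. We assume that an admissible family exists, and define, for $g\in\HH$,
$$
\Phi(g)=\text{the least number of steps that are not free for $g$, over all admissible families.}
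$$
Then $0\le\Phi\le4\kappa s^2$. A free step stays free under small perturbations of $g$, so $\Phi$ is upper semicontinuous, and in particular measurable.

\begin{prop}\label{prop:Phi}
We have $\var\,\Phi(f)\le C\kappa^2s^3$, where $C$ does not depend on $m$ or $\kappa$.
\end{prop}

We first describe how $\Phi$ can change. For a cell $c$ and $g\in\HH$, put $g_c=g/\psi_c$. Let $\Lambda_c(g)$ consist of the four corners of $c$ and of the critical points of the restrictions of $g_c$ to the four sides. For $p,p'\in\Lambda_c(g)$, not necessarily distinct, let
$$
\tau(p,p')=\sup\Big\{\min_\gamma g_c:\ \gamma\text{ is a path in $c$ from $p$ to $p'$}\Big\}.
$$
Let $\EE_c(g)$ be the set of all these numbers. It contains the values $g_c(p)=\tau(p,p)$, and has at most $|\Lambda_c(g)|^2$ elements. By Lemma \ref{lem:local}(ii), $|\EE_c(f)|$ has bounded moments of every order. Note that
\begin{equation}\label{eq:shift}
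\EE_c(g+a\psi_c)=\EE_c(g)+a\qquad\text{for }a\in\real .
\end{equation}

\begin{lem}\label{lem:stable}
Let $g,g'\in\HH$, and suppose that $|g-g'|\le b_c$ on each cell $c$ of $Q$. Then
$$
\Phi(g')\le\Phi(g)+\kappa\,\#\big\{c:\ \EE_c(g)\cap[0,4b_c]\neq\emptyset\big\}.
$$
\end{lem}

{\bf Proof:} Take an optimal family for $g$. Whenever $g(x_j)>0$, move $x_j$ to a point where $g$ is maximal on the component of $e_j\cap\{g>0\}$ that contains $x_j$. Free steps remain free. It now suffices to show that a step which is free for $g$, and lies in a cell $c$ with $\EE_c(g)\cap[0,4b_c]=\emptyset$, is also free for $g'$. Write $b=b_c$.

Let $x$ be an end of such a step, and let $I$ be the component of the positive set on its side that contains $x$. The maximum of $g_c$ on $I$ is attained at some $p\in\Lambda_c(g)$. It is positive, so it exceeds $4b$. By \eqref{eq:psi},
$$
g_c(x)\ge g(x)\ge g(p)>2b .
$$
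On the segment from $x$ to $p$, the minimum of $g_c$ is attained at $x$ or at a point of $\Lambda_c(g)\cap I$, and at such a point $g_c>4b$. So $g_c>2b$ on this segment.

Let $p'$ be obtained in the same way from the other end of the step. Since the step is free, $\tau(p,p')>0$, and hence $\tau(p,p')>4b$. The two ends are therefore joined in $c$ by a path on which $g_c>2b$. On this path $g>b$, so $g'>0$. \qed

\medskip
{\bf Proof of Proposition \ref{prop:Phi}:} We use \eqref{eq:ito}. Fix $t<1$, put $\sigma=\sqrt{1-t}$, and let $\varphi_\sigma$ be the density of $N(0,\sigma^2)$. For a cell $c$, write
$$
f=f^\perp+(\alpha+\beta)\psi_c,\qquad \alpha=\langle B_t,\psi_c\rangle,\quad\beta=\langle B_1-B_t,\psi_c\rangle .
$$
Here $\alpha\sim N(0,t)$ is independent of $f^\perp$, and $\beta\sim N(0,\sigma^2)$ is independent of $(B_t,f^\perp)$. By \eqref{eq:shift}, $\EE_c(f)=\EE_c(f^\perp)+\alpha+\beta$. Let $k_c=|\EE_c(f)|=|\EE_c(f^\perp)|$ and
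$$
R_c=\sum_{v\in\EE_c(f^\perp)}\varphi_\sigma(v+\alpha).
$$
Given $(B_t,f^\perp)$, the mean number of points of $\EE_c(f)$ in $[0,b]$, divided by $b$, is at most $k_c/\sigma$ and tends to $R_c$ as $b\downarrow0$. Lemma \ref{lem:stable} and dominated convergence then show that, almost surely, for all $h\in\HH$,
$$
\langle\nabla u(t,B_t),h\rangle=\lim_{\ve\downarrow0}\frac{\E[\Phi(f+\ve h)-\Phi(f)\mid B_t]}{\ve}
\le4\kappa\sum_{c\subset Q}\sup_c|h|\;\E[R_c\mid B_t].
$$
By the Cauchy--Schwarz inequality, Lemma \ref{lem:local}(i) and Jensen's inequality,
$$
\E\|\nabla u(t,B_t)\|^2\le C\kappa^2s\sum_{c\subset Q}\E[R_c^2].
$$
We have $R_c\le k_c/\sigma$. Integrating over $\alpha$, and using $t+\sigma^2=1$, we also get
$$
\E[R_c\mid f^\perp]=\sum_{v\in\EE_c(f^\perp)}\varphi_1(v)\le k_c .
$$
Thus $\E[R_c^2]\le\E[k_c^2]/\sigma\le C/\sigma$. Since $Q$ has $4s^2$ cells,
$$
\var\,\Phi(f)\le C\kappa^2s^3\int_0^1(1-t)^{-1/2}\,dt .
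$$
\qed

\subsection{Crossings of a square}
\label{subsec:square}

Let $X(Q)$ be the number of components of $Q\cap\{f>0\}$ that meet both vertical sides of $Q$.

\begin{prop}\label{prop:square}
For every integer $2\le s\le n/10$, we have $\E[X(Q)^2]\le Cs^{3/2}\log^2s$.
\end{prop}

{\bf Proof:} Let $G$ be the event that $f$ has fewer than $\kappa$ zeros on the boundary of every cell of $Q$. By Lemma \ref{lem:local}(ii), we can choose $\kappa\le C\log s$ so that $\Pb(G^c)\le s^{-4}$. On $G$, for each cell $c$, at most $\kappa$ components of $c\cap\{f>0\}$ meet $\partial c$, and the same holds for $c\cap\{f<0\}$.

Let $X'(Q)$ be the number of components of $Q\cap\{f<0\}$ that meet both horizontal sides of $Q$. For $m\ge1$, put
$$
A=G\cap\{X(Q)\ge m\},\qquad A'=G\cap\{X'(Q)\ge m\}.
$$
The rotation of $\Sp$ by a right angle about the centre of the chart preserves $Q$ and the grid. Combining it with $f\mapsto-f$ shows that $\Pb(A')=\Pb(A)$. Assume that this probability is positive.

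{\it On $A$, we have $\Phi(f)=0$.} Call {\it node} a component of some $c\cap\{f>0\}$ that meets $\partial c$. Join two nodes if their cells have a common side and the nodes share a point of that side. A component of $Q\cap\{f>0\}$ that crosses $Q$ is a finite union of nodes, and these nodes form a connected graph. (Two nodes that share only a corner are linked through the other cells at that corner.) A shortest path in this graph, from the left side of $Q$ to the right side, gives a route whose steps are all free and which uses each node at most once. Different components use different nodes, and there are at most $\kappa$ nodes in each cell. So $m$ crossing components give an admissible family with only free steps. In particular, admissible families exist.

{\it On $A'$, we have $\Phi(f)\ge m^2/\kappa$.} Turn a route into a curve, following a path in $c_j\cap\{f>0\}$ for a free step and a straight segment for any other step. This curve crosses $Q$ from left to right, so it meets each of the $m$ negative components that cross $Q$ from top to bottom. It can meet them only during steps that are not free. Each cell meets at most $\kappa$ of these components. Hence each of the $m$ routes has at least $m/\kappa$ steps that are not free.

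It follows that $|\Phi(f)-\E\Phi(f)|\ge m^2/(2\kappa)$ on all of $A$ or on all of $A'$. By Proposition \ref{prop:Phi},
$$
\Pb(A)\le\frac{4\kappa^2}{m^4}\,\var\,\Phi(f)\le\frac{C\kappa^4s^3}{m^4}.
$$
Therefore
$$
\E[X(Q)^2;G]\le\sum_{m\ge1}2m\min\big(1,C\kappa^4s^3m^{-4}\big)\le C\kappa^2s^{3/2}.
$$
Finally, $X(Q)$ is at most one plus the number of zeros of $f$ on the left side of $Q$. So $\E[X(Q)^4]\le Cs^4$, and $\E[X(Q)^2;G^c]\le C$ by the Cauchy--Schwarz inequality. \qed

\subsection{From long lines to crossings of squares}
\label{subsec:oblong}

Let $0<\delta<1/100$. A simple plane arc with endpoints $p,q$ is {\it $\delta$-oblong} if its diameter equals $|p-q|$ and its projection on the line orthogonal to $q-p$ has length at most $(1-\delta)|p-q|$. The next lemma says that an arc without large oblong sub-arcs is extremely tortuous.

\begin{lem}\label{lem:oblong}
For every $\eta\in(0,1)$ there are $\delta>0$ and $D_0<\infty$ with the following property. A simple plane arc of diameter $D\ge D_0$ contains either a $\delta$-oblong sub-arc of diameter at least $D^{1-\eta}$, or $D^4$ sub-arcs of diameter at least $2$ with disjoint interiors.
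\end{lem}

{\bf Proof:} Choose $\delta<1/100$ so small that $K=\lfloor1/(2\delta)\rfloor\ge20^{5/\eta}$, and suppose that the first alternative fails. We claim that every sub-arc of diameter $D'\ge2D^{1-\eta}$ contains $K$ sub-arcs of diameter at least $D'/20$ with disjoint interiors.

We construct nested arcs $\gamma_0\supset\gamma_1\supset\dots\supset\gamma_K$, where the endpoints $p_j,q_j$ of $\gamma_j$ realise its diameter $d_j$, and $d_j\ge(1-\delta)^jD'$. For $\gamma_0$ we take the part of the given sub-arc between two points at distance $D'$. Suppose that $\gamma_j$ is constructed, with $j<K$. Then $d_j\ge D'/2\ge D^{1-\eta}$, so $\gamma_j$ is not oblong. It thus contains points $y,z$, in this order from $p_j$, whose coordinates orthogonal to $q_j-p_j$ differ by more than $(1-\delta)d_j$.

Every point of $\gamma_j$ is within distance $d_j$ of both $p_j$ and $q_j$, and hence within distance $\sqrt3\,d_j/2$ of the line through them. Applying this to $z$ gives
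$$
|y-p_j|>(1-\delta-\sqrt3/2)\,d_j>d_j/10\ge D'/20 .
$$
We set aside the arc from $p_j$ to $y$. Inside the arc from $y$ to $z$, we choose $\gamma_{j+1}$ between two points that realise the diameter. The $K$ arcs set aside prove the claim.

Now apply the claim $i$ times in succession, where $i$ is the least integer with $20^i>D^\eta/2$. We obtain $K^i\ge(D^\eta/2)^{5/\eta}$ sub-arcs with disjoint interiors, each of diameter at least $20^{-i}D\ge D^{1-\eta}/10$. For large $D$, this is the second alternative. \qed

\medskip
{\bf Proof of Theorem \ref{th:long}:} Fix $\eta\in(0,1)$ and take $\delta$ from Lemma \ref{lem:oblong}. In this proof, constants may depend on $\eta$. Let $c_0>0$ be a small constant. If $L>\pi n$, then $M_L=0$. If $c_0n<L\le\pi n$, then $M_L(x)$ is at most a sum of boundedly many variables $M_{c_0n}(y)$. So we may assume that $L\le c_0n$.

Work in a chart centred at $x$. Each line counted by $M_L(x)$ contains an arc of diameter at least $L/2$ inside the disc of radius $3L$. Let $Z$ be the number of zeros of $f$ on the sides of the cells that meet this disc. An arc of diameter at least $2$ meets the grid in its interior, so $M_L(x)\le Z$. By Lemma \ref{lem:local}(ii), $\E[Z^6]\le CL^{12}$. This settles the case of bounded $L$, and it gives
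\begin{equation}\label{eq:Z}
\E[M_L(x)^2;\,Z>L^3]\le C .
\end{equation}

Now let $L$ be large and suppose that $Z\le L^3$. The second alternative of Lemma \ref{lem:oblong} would produce at least $(L/2)^4>L^3$ zeros on the grid. So each counted line contains a $\delta$-oblong arc, whose diameter $D$ lies in $[(L/2)^{1-\eta},6L]$. This arc lies in a rectangle of sides $D$ and $(1-\delta)D$, and joins the two short sides.

Consider a square $Q=[-s,s]^2$, in a chart of its own, such that
\begin{itemize}
\item its centre is within distance $\delta D/100$ of the centre of the rectangle;
\item its first axis makes an angle at most $\delta/100$ with the long sides of the rectangle;
\item $s$ is an integer with $(\frac12-\frac\delta4)D\le s\le(\frac12-\frac\delta8)D$.
\end{itemize}
On $B(x,10L)$, the change of charts differs from a Euclidean motion by a map with Lipschitz constant $O(L^2/n^2)$. This is at most $\delta/100$ if $c_0$ is small. In the chart of $Q$, the arc therefore stays strictly between the lines containing the horizontal sides of $Q$, and its endpoints lie beyond the two vertical sides. So it contains a left-to-right crossing of $Q$ that avoids the horizontal sides.

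For each dyadic range of $D$, a deterministic family of $C(L/D)^2$ squares contains a suitable square for every possible rectangle. We thus have a deterministic family $\cal Q$ of at most $CL^{2\eta}$ squares, all with $s\le3L$, such that each counted line crosses some $Q\in\cal Q$ in this way.

Suppose that $r$ different nodal lines cross the same $Q$, and order their crossings $\gamma_1,\dots,\gamma_r$ from bottom to top. Almost surely the nodal set is transversal to the sides of $Q$, by Bulinskaya's lemma \cite{AW}. So a crossing component of $Q\cap\{f>0\}$ runs alongside each $\gamma_i$. The components alongside $\gamma_i$ and $\gamma_j$ are separated by $\gamma_{i+1}$ whenever $j\ge i+2$. Hence $r\le2X(Q)$, and
$$
M_L(x)\le2\sum_{Q\in\cal Q}X(Q)\qquad\text{on }\{Z\le L^3\}.
$$
Proposition \ref{prop:square} and \eqref{eq:Z} give $\E[M_L^2]\le CL^{3/2+4\eta}\log^2L$, and $\eta$ is arbitrary. The last assertion of the theorem follows by covering $\Sp$ with $O(n^2/L^2)$ discs of radius $2L$. \qed

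\subsection{Nodal lines of a given size}
\label{subsec:local}

Let $L_j=2^j\log n$ for $j\ge0$. Choose $1$-Lipschitz functions $\chi_j\ge0$ with $\sum_j\chi_j=1$ on $[0,\infty)$, such that $\chi_0$ is supported in $[0,2L_0]$ and $\chi_j$ is supported in $[L_j/2,2L_j]$ for $j\ge1$. Then
\begin{equation}\label{eq:split}
N_n=\sum_{j:\,L_j\le2\pi n}N^{(j)},\qquad N^{(j)}=\sum_\gamma\chi_j(\diam\,\gamma),
\end{equation}
where $\gamma$ runs over the nodal lines. The first sum has $O(\log n)$ terms.

Fix $j$ and write $L=L_j$. For $x\in\Sp$, put
$$
w_x(\gamma)=\frac{(L-\dist(x,\gamma))_+}{\int(L-\dist(y,\gamma))_+\,d\nu(y)},\qquad
F_x=\sum_\gamma\chi_j(\diam\,\gamma)\,w_x(\gamma).
$$
This gives the averaging formula
\begin{equation}\label{eq:average}
N^{(j)}=\int F_x\,d\nu(x).
\end{equation}
The denominator of $w_x$ is at least $cL^3/n^2$, so $w_x\le C(n/L)^2$. Only lines that meet $B(x,L)$ and lie in $B(x,3L)$ contribute to $F_x$. For $j\ge1$, there are at most $M_{L/2}(x)$ of them. For $j=0$, each of them is the outer boundary of its own nodal domain in $B(x,3L)$. By the Faber--Krahn inequality every nodal domain has area at least $c$, so there are at most $CL^2$ such lines. Therefore
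\begin{equation}\label{eq:Fnorm}
\E[F_x^2]\le C(n/L)^4\,m_j,\qquad\text{where } m_0=L_0^4\text{ and } m_j=\E[M_{L_j/2}^2]\text{ for }j\ge1 .
\end{equation}

Let $J=\min(n,\lceil200L\rceil)$, let $\pi_x$ be the corresponding projection, and put $G_x=\E[F_x\mid\pi_xf]$.

\begin{lem}\label{lem:approx}
We have $\E[(F_x-G_x)^2]\le C$.
\end{lem}

{\bf Proof:} We may assume that $J<n$, since otherwise $G_x=F_x$. Let $f'$ be obtained from $f$ by resampling its component orthogonal to $V_x$. It suffices to bound $\E[(F_x(f)-F_x(f'))^2]$. By Courant's theorem, $F_x\le Cn^4$. We may therefore discard an event of probability $Cn^{-25}$, and assume that $f$ satisfies the conclusion of Lemma \ref{lem:local}(iii) and that $\|f'\|\le n$.

By \eqref{eq:highmodes}, $|e_m^x|\le e^{-|m|}$ on $B(x,5L)$ for $|m|>J$. Moreover $e^{-J}\le n^{-200}$. With the interior gradient estimate, this shows that $f'-f$ has $C^1$ norm at most $n^{-100}$ on $B(x,4L)$.

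Let $f_t=f+t(f'-f)$, for $0\le t\le1$. At a zero of $f_t$ in $B(x,4L)$ we have $|f|<n^{-30}$, and hence $|\nabla f_t|\ge n^{-30}/2$. The flow of the vector field $-(f'-f)\nabla f_t/|\nabla f_t|^2$ carries the zeros of $f$ to those of $f'$, with speed at most $2n^{-70}$, and it can be reversed. It therefore pairs the nodal lines of $f$ with those of $f'$, for all lines that contribute to $F_x(f)$ or to $F_x(f')$. Paired lines are at Hausdorff distance at most $2n^{-70}$.

The map $\gamma\mapsto\chi_j(\diam\,\gamma)w_x(\gamma)$ is $Cn^4$-Lipschitz for this distance, and there are $O(n^2)$ lines. So $|F_x(f)-F_x(f')|\le Cn^{-64}$. \qed

\subsection{Variance bounds}
\label{subsec:chaosbound}

\begin{prop}\label{prop:chaos}
With the notation above,
$$
\var\big(N^{(j)}\big)\le C\,m_j\min\Big(\frac{n^2\log n}{L},\ \frac{n^3}{L^3}\Big)+C .
$$
\end{prop}

{\bf Proof:} The functional $N^{(j)}$ is unchanged when $f$ is rotated or multiplied by a nonzero constant. Being even, it has no component in the chaoses of odd order. Its kernel of order two is a rotation invariant symmetric form on the irreducible representation $\HH$. Its component in the second chaos is thus a multiple of $\|f\|^2-(2n+1)$. This multiple is zero, because $N^{(j)}$ is a function of $f/\|f\|$, which is independent of $\|f\|$. Hence $N^{(j)}-\E N^{(j)}=\Pi_{\ge4}N^{(j)}$.

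Let $g_x^{(q)}\in V_x^{\otimes q}$ be the kernels of $G_x$. By \eqref{eq:average} and Lemma \ref{lem:approx},
\begin{equation}\label{eq:varchaos}
\var\big(N^{(j)}\big)\le2\sum_{q\ge4}q!\iint\langle g^{(q)}_x,g^{(q)}_y\rangle\,d\nu(x)\,d\nu(y)+C .
\end{equation}

Fix $q\ge4$ and drop it from the notation. By symmetry, $\|g_x\|$ does not depend on $x$, and $g_x$ is invariant under the rotations about $x$. Let $\dist(x,y)=n\theta$ and $r=n\sin\theta$. For an operator $T$ on $\HH$, write $T^{[i]}$ for $T$ acting on the $i$-th factor of $\HH^{\otimes q}$. Since $g_x\in V_x^{\otimes q}$ and $g_y\in V_y^{\otimes q}$,
\begin{equation}\label{eq:slots}
\langle g_x,g_y\rangle=\big\langle\pi_y^{[1]}\pi_y^{[3]}g_x,\ \pi_x^{[2]}\pi_x^{[4]}g_y\big\rangle,
\qquad
\|\pi_y^{[1]}\pi_y^{[3]}g_x\|\le\|\pi_y\pi_x\|\,\|\pi_y^{[1]}g_x\| .
\end{equation}

Define an operator $\Gamma$ by $\langle T^{[1]}g_x,g_x\rangle=\mathrm{tr}(T\Gamma)$ for all $T$. It is nonnegative, vanishes on $V_x^\perp$ and has trace $\|g_x\|^2$. It also commutes with the rotations about $x$, so it is diagonal in the basis $(e_m^x)$. By Lemma \ref{lem:poles},
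$$
\|\pi_y^{[1]}g_x\|^2=\sum_{|m|\le J}\Gamma_{mm}\,\|\pi_ye^x_m\|^2\le\frac{CJ}{r}\,\|g_x\|^2 .
$$
The same estimates hold with $x$ and $y$ exchanged. With \eqref{eq:slots} and Lemma \ref{lem:poles}, they give
$$
|\langle g_x,g_y\rangle|\le\frac{CJ}{r}\min\Big(1,\frac{J^2}{r}\Big)\|g_x\|^2,
$$
where $C$ does not depend on $q$.

Under $\nu$, the angle $\theta$ has density $\frac12\sin\theta$. Hence
$$
\int|\langle g_x,g_y\rangle|\,d\nu(y)\le\frac{CJ}{n}\,\|g_x\|^2\int_0^\pi\min\Big(1,\frac{J^2}{n\sin\theta}\Big)d\theta
\le\frac{CJ}{n}\min\Big(1,\frac{J^2\log n}{n}\Big)\|g_x\|^2 .
$$
We insert this in \eqref{eq:varchaos}. Since $\sum_qq!\,\|g_x^{(q)}\|^2\le\E[F_x^2]$ and $J\le CL$, the result follows from \eqref{eq:Fnorm}. \qed

\medskip
{\bf Proof of Theorems \ref{th:transfer} and \ref{th:var}:} For $j=0$, Proposition \ref{prop:chaos} gives $\var(N^{(0)})\le Cn^2\log^4n$. For $j\ge1$, the hypothesis of Theorem \ref{th:transfer} gives $m_j\le C_\ve n^\ve L^{2a}$, so that
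$$
\var\big(N^{(j)}\big)\le C_\ve\, n^\ve\log n\;\min\big(n^2L^{2a-1},\ n^3L^{2a-3}\big)+C .
$$
Since $1/2\le a\le1$, the minimum is largest at $L=\sqrt n$, where it equals $n^{3/2+a}$. Adding the $O(\log n)$ standard deviations in \eqref{eq:split} proves Theorem \ref{th:transfer}. By Theorem \ref{th:long} its hypothesis holds with $a=3/4$, which proves Theorem \ref{th:var}. \qed

\section{Discussion}
\label{sec:discussion}

{\scshape What remains of the conjectured upper bound:}

Proposition \ref{prop:chaos} and Theorem \ref{th:long} locate the gap between $n^{9/4}$ and $n^2$. The nodal lines of size $L$ contribute at most $n^\ve\min(n^2L^{1/2},\,n^3L^{-3/2})$ to the variance. The conjectured order therefore holds, as an upper bound, for the lines of diameter $n^{o(1)}$ and for those of diameter at least $n^{2/3}$. The worst scale is $L=\sqrt n$, the width of a Gaussian beam that stays focused around the whole sphere. To obtain $\var(N_n)\le n^{2+\ve}$ it would suffice to prove $\E[X(Q)^2]=O(s^{1+\ve})$ for squares, since Section \ref{subsec:oblong} turns such a bound into one on $M_L$. This is far weaker than what the percolation model predicts.

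\medskip
\noindent{\scshape The exponent $3/4$:}

In Proposition \ref{prop:Phi}, the factor $s^3$ is the product of the number of cells and of the factor $s$ in Lemma \ref{lem:local}(i). The latter reflects the concentration of the spectrum on a single frequency, and it cannot be improved. Without it, the argument would give exactly the exponent $1/2$ needed in Theorem \ref{th:transfer}. We have bounded the influence of a cell on $\Phi$ by the density of all its exceptional values. A natural way forward is to show that most of these values have no effect on long crossings. This calls for a two-arm estimate of the kind proved for Bernoulli percolation by Aizenman, Kesten and Newman \cite{AKN}, which we have not established for random waves.

\end{document}
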